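\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\newcommand{\Go}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\tA}{\tilde A}
\newcommand{\tri}{\triangle}
\newcommand{\drr}{\frac{dr}{r}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\SO}{SO}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}

\title{The Read--Shockley Law with Arbitrary Dislocations in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Read--Shockley law for grain boundaries from nonlinear elasticity, in every dimension $d\ge2$ and with the exact coefficient. Nothing is assumed about the shape or the separation of the dislocations.

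First we show that configurations with energy of surface order converge to rotation fields which change only by jumps, and that a small jump $\theta$ costs at least a multiple of $\theta|\log\theta|$ per unit area. Second we identify the coefficient: it is the convexified line tension of the dislocation content of the boundary. Both proofs apply a rigidity estimate for fields with non-vanishing curl on all length scales.
\end{abstract}

\section{Introduction}

A piece of metal usually consists of grains with different lattice orientations, and the boundaries between the grains carry energy. Read and Shockley \cite{rs} computed this energy for a small misorientation $\theta$. They described the boundary as a periodic row of straight dislocations, used linear elasticity, and found an energy per area of the form $E_0\theta(E_1-\log\theta)$ with an explicit $E_0$. Their arrangement of dislocations is an ansatz. One would like to obtain the law by minimising a frame-indifferent energy over all arrangements.

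Lauteri and Luckhaus \cite{ll1} introduced a model for this purpose and proved that $\theta|\log\theta|$ is the correct order in the plane. Fortuna, Garroni and Spadaro \cite{fgs} derived its $\Gamma$-limit, again in the plane, with a surface tension lying between two multiples of $\theta|\log\theta|$. To our knowledge, two problems have remained open: to prove the law in dimension three, and to prove that the predicted coefficient is correct, even in dimension two.

In three dimensions dislocations form loops, nodes and tangles, and the planar ball construction is not available. The derivations of line tension in \cite{cgo,gms,cgma} assume that the dislocations are dilute. This assumption was avoided for dislocations in a single slip plane \cite{cgm} and in two-dimensional models \cite{dgp,gi}.

Here we solve both problems, in every dimension. Let us describe the result informally. A configuration is a matrix field $A$ together with an arbitrary core region of thickness at least $\ep$. Outside the core, $A$ is curl-free and its circulations lie in a lattice $\ep\Lambda$. The energy is
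$$\frac1\ep\Big(\int W(A)+\text{volume of the core}\Big).$$
Let $\Phi(R,n)$ be the least energy per area, as $\ep\to0$, of a transition from the identity $I$ to the rotation $R$ across a plane with normal $n$. We show (Theorem~\ref{thm:sharp}) that
$$\Phi(R,n)=(1+o(1))\;g\big(n\wedge(R-I)\big)\,|\log\theta|\qquad\text{as }\theta=|R-I|\to0,$$
where $g$ is an explicit norm determined by $\Lambda$ and the elastic constants. We also show (Theorem~\ref{thm:compact}) that bounded energy forces the orientation to change only by jumps.

Our starting point is the approach of Aumann \cite{au} to crystals with arbitrary defects. He continues the field into the defects and splits off a part controlled by its exterior derivative. The rest is closed, so the theorem of Friesecke, James and M\"uller \cite{fjm} applies to it. Used once on the whole body, this bounds the change of orientation linearly in the amount of defects and misses the logarithm. We use it on every ball instead, only to linearise the strain there. The logarithm then comes from adding up the scales.

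The remaining ingredients are the following. Combinations of Burgers vectors of small triangles can be read off from the strain, by Maxwell's correspondence between piecewise linear Airy functions and self-stressed frameworks. Where this fails, several dislocations merge, and a concave power of the Burgers vector decreases. This replaces the ball construction. The exact coefficient comes from a blow-up at a random point and a random scale. The idea of decomposing the energy into scales and showing that most of them are good goes back to \cite{cgm}.

Section~\ref{sec:rigidity} contains the rigidity estimate. In Section~\ref{sec:gb} we define the model, state and prove the main results, and compute the coefficient in examples.

\section{A Rigidity Estimate}\label{sec:rigidity}

\subsection{Statement of the Rigidity Estimate}

For a matrix field $A$ on a subset of $\R^d$ we write $(\Curl A)_{jl}=\partial_j(Ae_l)-\partial_l(Ae_j)$. This is the exterior derivative of the rows of $A$. Throughout we fix $p=1+\frac1{2d}$.

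\begin{thm}\label{thm:rigidity}
There is $C=C(d)$ such that for every ball $B$ of radius $r$ and every smooth $A:\overline B\to\R^{d\times d}$ there are $R\in\SO(d)$ and a decomposition $A-R=\beta_1+\beta_2$ with
$$\fint_B|\beta_1|^2\le C\fint_B\dist^2(A,\SO(d)),\qquad
\Big(\fint_B|\beta_2|^p\Big)^{1/p}\le Cr\fint_B|\Curl A|.$$
\end{thm}

This is a variant of \cite[Theorem~2.1]{au}, and we claim no novelty for it. Related estimates are proved in \cite{cgp,msz,ll2,cg}. What matters below is that the two parts are kept apart and that $p>1$.

\subsection{Proof of the Rigidity Estimate}

The homotopy operator of Iwaniec and Lutoborski \cite{il} gives $A=\nabla u+Z$ with
$$|Z(x)|\le C\int_B|x-y|^{1-d}\,|\Curl A(y)|\,dy.$$
Since $p<d/(d-1)$, Young's inequality shows that $Z$ obeys the bound claimed for $\beta_2$. Moreover, $\dist(\nabla u,\SO(d))\le\dist(A,\SO(d))+|Z|$.

Now we use the rigidity theorem with mixed growth \cite[Theorem~1.1]{cdm}. It states that if $\dist(\nabla u,\SO(d))\le f_1+f_2$ on a ball, then $\nabla u-R=F_1+F_2$ for some $R\in\SO(d)$, with $\|F_1\|_{L^2}\le C\|f_1\|_{L^2}$ and $\|F_2\|_{L^p}\le C\|f_2\|_{L^p}$. The constant is scale invariant. We take $\beta_1=F_1$ and $\beta_2=F_2+Z$. \qed

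\section{The Energy of Grain Boundaries}\label{sec:gb}

\subsection{Definition of the Model}

The model has two components.
\begin{enumerate}
\item A lattice $\Lambda\subset\R^d$ of full rank, the set of Burgers vectors.
\item A Borel function $W:\R^{d\times d}\to[0,\infty)$ which vanishes on $\SO(d)$, is $C^2$ near $\SO(d)$, and satisfies $W(AR)=W(A)$ for $R\in\SO(d)$ and $W\ge c\dist^2(\cdot,\SO(d))$ for some $c>0$.
\end{enumerate}
As in \cite{au}, the field $A$ maps the body to the lattice, so rotations of the body act from the right. We set $Q(M)=\frac12D^2W(I)[M,M]$. This form depends only on $\sym M$ and is positive definite on symmetric matrices.

\subsubsection{Configurations and Their Energy}

Let $\Omega\subset\R^d$ be open and bounded, and let $\ep>0$. A \emph{configuration} consists of a field $A\in L^2(\Omega,\R^{d\times d})$ and a \emph{core} $\Co$, which is the closed $\ep$-neighbourhood of an arbitrary set. We require that $\Curl A=0$ in $\Omega\setminus\Co$ and that the circulation of $A$ along every closed curve in $\Omega\setminus\Co$ lies in $\ep\Lambda$. Circulations are defined by mollifying $A$. The values of $A$ in the core play no role, and we set $A=I$ there. The energy in $U\subseteq\Omega$ is
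$$\En_\ep(A,\Co;U)=\frac1\ep\Big(\int_UW(A)\,dx+|\Co\cap U|\Big).$$
Up to normalisation, this is the model of \cite{ll1,fgs}, written in dimension $d$.

Let $\square_n$ be an open unit cube centred at $0$ with two faces orthogonal to the unit vector $n$. For $R\in\SO(d)$ the \emph{grain boundary energy} is
$$\Phi(R,n)=\inf\liminf_{\ep\to0}\En_\ep(A_\ep,\Co_\ep;\square_n).$$
The infimum is taken over all sequences of configurations in $\square_n$ which converge in $L^1$ to $I$ on $\{x\cdot n<0\}$ and to $R$ on $\{x\cdot n>0\}$. By frame indifference it is no restriction that one of the rotations is $I$.

\subsubsection{The Line Tension}

For a vector $\xi$ and a matrix $M$ let $(\xi\wedge M)_{jl}=\xi_jMe_l-\xi_lMe_j$. Let $\tau$ be a unit simple $2$-form, that is, an oriented plane $\Pi_\tau$. The flat dislocation with Burgers vector $b$ and normal plane $\Pi_\tau$ is the measure
$$T_{b,\tau}=b\otimes\tau\;\Ha^{d-2}|_{\Pi_\tau^\perp}.$$
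For a unit vector $\xi\in\Pi_\tau$, the solutions of $\xi\wedge M=b\otimes\tau$ are $M=b\otimes\xi^\perp+a\otimes\xi$ with $a\in\R^d$. Let $M(\xi)$ be the one which minimises $Q$. The \emph{line tension} is
\begin{equation}\label{eq:psi}
\psi(b,\tau)=\frac1{4\pi^2}\int_{\xi\in\Pi_\tau,\;|\xi|=1}Q(M(\xi))\,d\Ha^1(\xi).
\end{equation}
It is continuous and comparable to $|b|^2$.

This is the classical prelogarithmic factor. Indeed, let $\beta_{b,\tau}$ be the inverse Fourier transform on $\Pi_\tau$ of $-iM(\xi/|\xi|)/|\xi|$, extended constantly along $\Pi_\tau^\perp$. It is smooth off $\Pi_\tau^\perp$ and homogeneous of degree $-1$, and $\Curl\beta_{b,\tau}=T_{b,\tau}$. The planar Fourier transform maps $e^{im\vartheta}/|x|$ to $2\pi(-i)^{|m|}e^{im\vartheta}/|\xi|$. Hence the integral of $Q(\beta_{b,\tau})$ over the unit circle of $\Pi_\tau$ equals $\psi(b,\tau)$.

Finally, for an $\R^d$-valued $2$-form $\alpha$ we define
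$$g(\alpha)=\inf\Big\{\sum_i\lambda_i\psi(b_i,\tau_i)\;\Big|\;\lambda_i\ge0,\ b_i\in\Lambda,\ \sum_i\lambda_i\,b_i\otimes\tau_i=\alpha\Big\}.$$
Since $\psi(b,\tau)\ge c|b|$ on $\Lambda$, this is a norm. In the plane it is the relaxed self-energy of \cite{glp}.

\subsection{The Main Results}

\begin{thm}\label{thm:compact}
Let $\ep\to0$ and let $(A_\ep,\Co_\ep)$ be configurations in $\Omega$ with bounded energy. Then a subsequence of $A_\ep$ converges in $L^2$ to some $A_0\in BV(\Omega,\SO(d))$. The derivative of $A_0$ is concentrated on the jump set $J$. With $\theta=|A_0^+-A_0^-|$ and some $c=c(d,\Lambda,W)>0$, we have along this subsequence
$$c\int_J\theta\,(1+|\log\theta|)\,d\Ha^{d-1}\le\liminf_{\ep\to0}\En_\ep(A_\ep,\Co_\ep;\Omega).$$
\end{thm}

\begin{thm}\label{thm:sharp}
As $\theta=|R-I|\to0$ we have, uniformly in $n$,
$$\Phi(R,n)=(1+o(1))\;g\big(n\wedge(R-I)\big)\,|\log\theta|.$$
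\end{thm}

The form $n\wedge(R-I)$ is the dislocation content given by Frank's formula. Its size is comparable to $\theta$, because the two largest singular values of $R-I$ agree. For angles which are not small one may use the whole interface as core. Hence $\Phi(R,n)$ is comparable to $\theta(1+|\log\theta|)$ for all $R$.

Let us point out what is not claimed. We do not determine the term of order $\theta$, and we do not construct recovery sequences for general limits $A_0$. As in \cite{ll1}, the field $A$ is single-valued, so rotations which differ by a lattice symmetry are not identified.

\subsection{Proof of the Main Results}

In Subsection~\ref{ss:local} we smooth the core and linearise on balls. In Subsections~\ref{ss:tri} and~\ref{ss:scales} we bound the Burgers vectors on all scales together by the energy. Subsection~\ref{ss:sharp} makes this bound sharp, and Subsection~\ref{ss:chain} converts it into a bound for the limit $A_0$. The construction is given in Subsection~\ref{ss:upper}, and the theorems follow in Subsection~\ref{ss:results}.

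The symbol $\lesssim$ hides constants depending only on $d$, $\Lambda$ and $W$. We mostly work in \emph{lattice units}, that is, we rescale space so that $\ep=1$. Then $U$ denotes the rescaled domain, and
$$e=W(A)+1_\Co,\qquad E=\int_Ue=\ep^{1-d}\En_\ep.$$
We fix large dimensional constants $C_0\ll C_1$ and set, for $r\ge1$,
$$U_r=\{x\mid B(x,C_1r)\subset U\},\qquad B_{x,r}=B(x,C_0r/4),\qquad h(x,r)=r^{2-d}\int_{B(x,C_0r)}e.$$
Note that $\int_{U_r}h(x,r)\,r^{-2}dx\lesssim E$.

\subsubsection{Linearisation on Balls}\label{ss:local}

Let $\tA$ be the convolution of $A$ with a fixed mollifier supported in the unit ball. For small $\delta>0$ let $V_\delta$ be the same mollification of the truncated strain
$$\big((AA^T)^{1/2}-I\big)\,1_{\{\dist(A,\SO(d))\le\delta\}}.$$
We set $V_\delta=0$ outside $U_1$. Frame indifference, Taylor's formula and Jensen's inequality give
\begin{equation}\label{eq:V}
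\int Q(V_\delta)\le(1+\omega(\delta))E,\qquad\text{where }\omega(\delta)\to0\text{ as }\delta\to0.
\end{equation}
We say that a loop \emph{touches} the core if its distance from $\Co$ is at most $1$. Along all other loops the circulation of $\tA$ lies in $\Lambda$.

\begin{lem}\label{lem:local}
Let $r\ge1$, $x\in U_r$ and $h=h(x,r)$. There is $R=R(x,r)\in\SO(d)$ such that, with averages over $B(x,C_0r/2)$,
\begin{gather}
\fint|\Curl\tA|\lesssim\frac h{r^2},\qquad\fint|\tA-R|\lesssim\frac{\sqrt h+h}r,\label{eq:loc1}\\
\fint\big|\sym(R^T\tA-I)-R^TV_\delta R\big|\le C_\delta\Big(\frac h{r^2}+\min\Big\{\frac hr,\Big(\frac hr\Big)^p\Big\}\Big).\label{eq:loc2}
\end{gather}
Moreover, let $\Gamma$ be a loop in $B(0,2\sqrt d\,r)$ of length $\lesssim r$. Then the fraction of the points $y\in B_{x,r}$ for which $y+\Gamma$ touches the core is $\lesssim h/r$.
\end{lem}

\begin{proof}
The core is a union of unit balls. Hence
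\begin{equation}\label{eq:near}
\int_{B(y,4)}e\gtrsim1\qquad\text{if }\dist(y,\Co)\le2.
\end{equation}
The field $\Curl\tA$ vanishes at distance more than $1$ from $\Co$, and $|\nabla\tA(y)|\lesssim1+\int_{B(y,1)}e$. So $|\Curl\tA(y)|\lesssim\int_{B(y,4)}e$, which gives the first estimate. The last assertion follows from \eqref{eq:near} by covering $\Gamma$ with $\lesssim r$ unit balls.

Next, $\int_{B(y,1)}|A-\tA|^2\lesssim\int_{B(y,4)}e$. If $B(y,2)$ misses the core, this follows from \cite{fjm}, and otherwise from \eqref{eq:near}. We apply Theorem~\ref{thm:rigidity} to $\tA$ on a slightly larger ball. This gives $A-R=\beta_1+\beta_2$ with
$$\fint|\beta_1|^2\lesssim h/r^2,\qquad\fint|\beta_2|^p\lesssim(h/r)^p,$$
and the second estimate follows. Before mollification, the integrand in \eqref{eq:loc2} is at most
$$C_\delta\big(e+\min\{|A-R|,|A-R|^2\}\big)\le C_\delta'\big(e+|\beta_1|^2+\min\{|\beta_2|,|\beta_2|^p\}\big)$$
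by Taylor's formula. This proves \eqref{eq:loc2}.
\end{proof}

We may choose $R(x,r)$ measurably.

\subsubsection{Burgers Vectors of Triangles}\label{ss:tri}

We use the triangulation of $\R^d$ cut out by the hyperplanes $x_i\in\Z$ and $x_i-x_j\in\Z$. Let $\mathcal F$ be a finite set of representatives of its two-dimensional faces modulo translations. Each coordinate square consists of two such triangles.

The plane of a triangle $\tri$ is tiled, within the triangulation, by translates of $\tri$ and $-\tri$. Let $\tri^*$ be the dilate of $\tri$ by the factor $4$ about its centroid. It consists of ten tiles of the first kind and six of the second, and it contains all tiles which share a vertex with $\tri$.

For a continuous matrix field $\beta$ we write $b(\tri)=\oint_{\partial\tri}\beta$. We denote by $b_2(\tri^*)$ the second largest of the sixteen numbers $|b(\tri')|$, where $\tri'$ is a tile of $\tri^*$.

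\begin{lem}\label{lem:frame}
There are finitely many triangles $\tri_i$ and finitely many measures $\nu_i$ such that, for all $\beta$ and all $\tri\in\mathcal F$,
$$|b(\tri)|\lesssim\sum_i|\langle\nu_i,\sym\beta\rangle|+\sum_ib_2(\tri_i^*).$$
Each $\nu_i$ is a finite sum of constant symmetric matrices times length measure on segments, and $\nu_i(\R^d)=0$.
\end{lem}

\begin{proof}
We first bound the part $b^\parallel(\tri)$ of $b(\tri)$ which is tangential to $\tri$, for an arbitrary triangle. Let $v$ be a vertex of $\tri$, and let $f_v$ be the piecewise linear hat function at $v$ in the plane of $\tri$. We orient all tiles equally and consider
$$X_v=\sum_{\tri'\ni v}b(\tri')\cdot\nabla^\perp f_v|_{\tri'}.$$
Across an edge with unit tangent $t$, the vector $\nabla^\perp f_v$ jumps by a multiple of $t$. Thus $X_v$ is a linear combination of the edge integrals of $t\cdot\beta t$, that is, $X_v=\langle\nu,\sym\beta\rangle$ with $\nu$ of the stated form. Since $X_v=0$ for constant $\beta$, we have $\nu(\R^d)=0$.

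The three vectors $\nabla^\perp f_v|_\tri$ span the plane of $\tri$. Either $|b(\tri)|\le b_2(\tri^*)$, or all other tiles of $\tri^*$ satisfy this bound. In both cases
\begin{equation}\label{eq:tang}
|b^\parallel(\tri)|\lesssim\sum_v|X_v|+b_2(\tri^*).
\end{equation}

Now we treat the normal part. Suppose that $b^\parallel=0$ for all triangles in a fixed large cube. On a $d$-simplex with edge vectors $u_1,\dots,u_d$ at one vertex, the closed cochain $b$ is obtained by integrating a constant $\R^d$-valued $2$-form $\alpha$. Let $t_{ijl}=\alpha(u_i,u_j)\cdot u_l$. The triangles through the chosen vertex give $t_{iji}=0$. The other triangles then give $t_{lij}=t_{jli}$. Hence $t$ is an alternating $3$-form.

For two simplices with a common facet, the $3$-forms agree whenever two arguments are parallel to the facet, and therefore they are equal. So $\alpha$ is the same on the whole cube. In particular $b(\tri)=b(\tri')$ for an adjacent tile $\tri'$ in the plane of $\tri$.

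By linear algebra it follows that, for every $\beta$, the difference $|b(\tri)-b(\tri')|$ is bounded by a constant times the sum of the $|b^\parallel|$ over the cube. Since $\min\{|b(\tri)|,|b(\tri')|\}\le b_2(\tri^*)$, the lemma follows from \eqref{eq:tang}.
\end{proof}

\subsubsection{Summation over the Scales}\label{ss:scales}

From now on $b$ denotes the circulation of $\tA$. Let $O\in\SO(d)$, $0<\sigma\le p-1$ and $\gamma=1-\sigma$. For $K\ge0$ we define
$$P_K(r)=r^{-2}\sum_{\tri\in\mathcal F}\int_{U_{16r}}|b(x+rO\tri)|^\gamma\,1_{\{|b(x+rO\tri)|\ge K\}}\,dx.$$

\begin{lem}\label{lem:scales}
For every configuration there is a rotation $O$ such that for all $\sigma$, all $r_0\ge2$ and all $K\in\{0\}\cup[1,\infty)$
$$\int_{r_0}^\infty P_K(r)\drr\lesssim E\Big(\frac1{1+K}+\frac1{\sigma^2\log r_0}\Big).$$
Moreover, $P_0(4r)\le P_0(r)$.
\end{lem}

\begin{proof}
\emph{The elastic part.} Let $V=V_\delta$ for a fixed small $\delta$. Let $\nu_i^{r,O}$ be $\nu_i$ rotated by $O$ and dilated by $r$, keeping its total variation. Let $\Gamma(r)$ be the sum of the squared $L^2$-norms of the functions $x\mapsto\int V(x+y)\,d\nu_i^{r,O}(y)$, taken over all $i$ and all pairs of entries of $V$ and $\nu_i^{r,O}$.

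We have $|\hat\nu_i(\xi)|\lesssim|\xi|$ since $\nu_i(\R^d)=0$. The Fourier transform of length measure on a segment with direction $t$ is $O(\min\{1,|\xi\cdot t|^{-1}\})$. Hence the mean of $|\hat\nu_i|^2$ over the sphere of radius $|\xi|$ is $O(|\xi|^{-1})$. By Plancherel's theorem, the mean over $O$ of $\int_0^\infty\Gamma(r)\,dr/r$ is $\lesssim\|V\|_{L^2}^2$. So we can fix $O$ with
\begin{equation}\label{eq:square}
\int_0^\infty\Gamma(r)\drr\lesssim E.
\end{equation}

\emph{Merging.} Let $P(r)$ be defined like $P_0(r)$, but with the domain $U_r$, and let
$$D(r)=r^{-2}\sum_{\tri\in\mathcal F}\int_{U_{4r}}b_2(x+4rO\tri)^\gamma\,dx.$$
For $a\ge a'\ge0$ we have
$$(a+a')^\gamma\le a^\gamma+a'^\gamma-(2-2^\gamma)a'^\gamma,\qquad 2-2^\gamma\ge\sigma.$$
The circulation of a triangle is the sum of the circulations of its sixteen tiles. Since $C_1$ is large, all subdivisions of a triangle of size $4r$ based in $U_{4r}$ are based in $U_r$. Therefore
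\begin{equation}\label{eq:merge}
P(4r)\le P(r)-\tfrac\sigma{16}D(r),\qquad P(64r)\le P_0(r),\qquad P_0(4r)\le P_0(r).
\end{equation}
By Stokes' theorem and Lemma~\ref{lem:local}, we also have $P(r)\lesssim E$ for $r\ge1$.

\emph{One scale.} We divide space into cubes of side $r$. On a cube which meets $U_{16r}$, we take $R$ and $h$ from Lemma~\ref{lem:local} at its centre. We apply Lemma~\ref{lem:frame}, rotated and rescaled, to $R^T\tA-I$. For $x$ in the cube this gives
$$|b(x+rO\tri)|\lesssim X(x)+X'(x)+\sum_ib_2(x+rO\tri_i^*).$$
Here $X$ comes from $R^TVR$, so that $r^{-2}\int X^2\lesssim\Gamma(r)$. The term $X'$ comes from the error in \eqref{eq:loc2}, so that on the cube
$$\fint X'\lesssim h/r+h\min\{1,(h/r)^{p-1}\}.$$

Let $b_0\in(0,1]$ be a lower bound for the length of the non-zero vectors in $\Lambda$. If $|b|\ge K\ge b_0$, then one of the three terms is $\gtrsim|b|$. Consequently
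$$|b|^\gamma1_{\{|b|\ge K\}}\lesssim K^{-1}X^2+(X')^\gamma1_{\{X'\ge c\}}+\sum_ib_2(x+rO\tri_i^*)^\gamma$$
with a constant $c>0$. We bound the mean of the middle term over the cube. If $h\le\sqrt r$, it is $\lesssim\fint X'\lesssim hr^{-(p-1)/2}$. If $h>\sqrt r$, it is $\lesssim h^\gamma\le hr^{-\sigma/2}$ by Jensen's inequality.

Triangles with $0<|b|<b_0$ touch the core. By Lemma~\ref{lem:local} they contribute $\lesssim E/r$ to $P_0(r)$. Altogether, for $K\in\{0\}\cup[1,\infty)$,
\begin{equation}\label{eq:one}
P_K(r)\lesssim\frac{\Gamma(r)}{1+K}+D(r)+Er^{-\sigma/2}.
\end{equation}

\emph{Summation.} By \eqref{eq:merge} we have, for all $r_0\ge1$,
\begin{equation}\label{eq:tele}
\int_{r_0}^\infty D(r)\drr\le\frac{16}\sigma\int_{r_0}^{4r_0}P(r)\drr.
\end{equation}
We first take $r_0=1$. Together with \eqref{eq:square}, \eqref{eq:merge} and \eqref{eq:one}, this gives $\int_1^\infty P(r)\,dr/r\lesssim E/\sigma$. Since $P(4r)\le P(r)$, the right-hand side of \eqref{eq:tele} is then $\lesssim E/(\sigma^2\log r_0)$ for every $r_0\ge2$. The same bound holds for $E\int_{r_0}^\infty r^{-\sigma/2}\,dr/r$. Integrating \eqref{eq:one} proves the lemma.
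\end{proof}

We keep this rotation $O$ and call its frame the \emph{coordinate frame}. Next we remove the exponent $\gamma$ where the energy is not too concentrated. Let $\ell$ be a large parameter, which will later be $|\log\theta|$. We set $\sigma=1/\log\ell$ and consider only scales
$$e^{\sqrt\ell}\le r\le e^{2\ell}.$$
On these scales every fixed power of $\ell$ is negligible compared with every fixed positive power of $r$. We define
\begin{gather*}
\Go_r=\{x\in U_{32r}\mid h(x,r)\le\ell^9\},\\
m_K(x,r,\rho)=\Big(\frac r\rho\Big)^2\sum_{\tri\in\mathcal F}\fint_{B_{x,r}}|b(y+\rho O\tri)|\,1_{\{|b(y+\rho O\tri)|\ge K\}}\,dy.
\end{gather*}

\begin{lem}\label{lem:mass}
For $0<\rho\le r$ we have $m_0(x,r,\rho)\lesssim h(x,r)$. For $\ell^{-4}r\le\rho\le r$ we have
$$\int_{\Go_r}m_K(x,r,\rho)\,\frac{dx}{r^2}\lesssim P_K(\rho)+\ell^{-2}E.$$
\end{lem}

\begin{proof}
The first claim follows from Stokes' theorem and \eqref{eq:loc1}. The gradient of $y\mapsto b(y+\rho O\tri)$ is a line integral of $\Curl\tA$ along the boundary of the triangle. So $\fint(|b|+r|\nabla b|)\lesssim h$ on $B_{x,r}$, and Sobolev's inequality gives
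$$\fint|b|\,1_{\{|b|>N\}}\lesssim h\,(h/N)^{1/(d-1)}.$$
We choose $N=\ell^{10d}$. For $x\in\Go_r$, the values $|b|>N$ then contribute $\lesssim\ell^{-2}h$ to $m_K$. For the other values we use $|b|\le N^\sigma|b|^\gamma=e^{10d}|b|^\gamma$ and Fubini's theorem.
\end{proof}

Let $\varphi$ be the convolution of the indicator function of $O[-\frac12,\frac12]^d$ with a fixed smooth even probability density supported in the unit ball. With $\varphi_r=r^{-d}\varphi(\cdot/r)$ we set
$$w_r=\tA*\varphi_r.$$
The integral of a component of $\Curl\tA$ over the corresponding coordinate square is a circulation. Hence $r^2|\Curl w_r(x)|\lesssim m_0(x,r,r)$, and
\begin{equation}\label{eq:crude}
\int_{\Go_r}|\Curl w_r|\,dx\lesssim P_0(r)+\ell^{-2}E.
\end{equation}

\subsubsection{The Sharp Estimate}\label{ss:sharp}

We fix a radial function $k\in C_c^\infty(B(0,1))$ with $\int k=0$ and $\int_0^\infty\hat k(t)^2\,dt/t=1$, and write $k_\lambda=\lambda^{-d}k(\cdot/\lambda)$. By Plancherel's theorem,
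\begin{equation}\label{eq:LP}
\int_0^\infty\!\!\int Q(k_r*V_\delta)\,dx\drr=\int Q(V_\delta).
\end{equation}
Let $\mathcal S$ be the Saint-Venant operator,
$$(\mathcal SY)_{ijlm}=\partial_i\partial_lY_{jm}+\partial_j\partial_mY_{il}-\partial_i\partial_mY_{jl}-\partial_j\partial_lY_{im}.$$
For every field $\beta$ we have $\mathcal S(\sym\beta)=\mathcal S'(\Curl\beta)$, where $\mathcal S'$ is a first order operator with constant coefficients. We call a symmetric field $Y$ \emph{compatible} with $T$ if $\mathcal SY=\mathcal S'T$. This relation is local and is preserved under distributional limits. At $\xi\ne0$, the kernel of the symbol of $\mathcal S$ consists of the matrices $\sym(a\otimes\xi)$.

\begin{lem}\label{lem:tangent}
Let $T=b\otimes\tau\,\Ha^{d-2}|_\Sigma$ be a finite measure, where $\Sigma$ is countably $(d-2)$-rectifiable with normal plane $\Pi_\tau$, and $b(y)\in\Lambda\setminus\{0\}$. Let $\lambda\to0$, and let $Y_\lambda$ be compatible with $k_\lambda*T$ in $\{\varphi>0\}$. Then
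$$\liminf_{\lambda\to0}\int\varphi\,Q(Y_\lambda)\ge\int_\Sigma\varphi\,\psi(b,\tau)\,d\Ha^{d-2}\ge g\Big(\int\varphi\,dT\Big).$$
\end{lem}

\begin{proof}
The second inequality is Jensen's inequality. For the first one, we begin with a flat dislocation. Suppose that $Y$ is compatible with $k*T_{b,\tau}$ in $\R^d$, is constant along $\Pi_\tau^\perp$, and is square integrable on $\Pi_\tau$. Then $Y-\sym(k*\beta_{b,\tau})$ is annihilated by $\mathcal S$. So its planar Fourier transform has the form $\sym(a(\xi)\otimes\xi)$. The minimality of $M(\xi)$, Plancherel's theorem and \eqref{eq:psi} give
\begin{equation}\label{eq:flat}
\int_{\Pi_\tau}Q(Y)\ge\psi(b,\tau).
\end{equation}

Let $Z_\tau$ be the product of the open balls of radius $L$ in $\Pi_\tau$ and of radius $L'$ in $\Pi_\tau^\perp$. Let $v(t)$ be the volume of a $(d-2)$-dimensional ball of radius $t$, and let $\eta>0$. If $L$ is large, and $L'$ is large depending on $L$, then every $Y$ which is compatible with $k*T_{b,\tau}$ in $Z_\tau$ satisfies
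\begin{equation}\label{eq:cyl}
\int_{Z_\tau}Q(Y)\ge(\psi(b,\tau)-\eta)\,v(L').
\end{equation}
Otherwise we average counterexamples over translations along $\Pi_\tau^\perp$, and take weak limits as $L'\to\infty$ and then as $L\to\infty$. The result contradicts \eqref{eq:flat}.

At almost every $y\in\Sigma$, the blow-ups of $T$ converge to $T_{b(y),\tau(y)}$, and those of $\Ha^{d-2}|_\Sigma$ converge to the measure on the tangent plane. By Egorov's theorem we find $L\le\eta L'$ and a compact set $\Sigma'\subset\Sigma\cap\{\varphi>0\}$, missing arbitrarily little measure, on which this convergence is uniform and \eqref{eq:cyl} holds. Weak lower semicontinuity gives, for $y\in\Sigma'$,
$$\liminf_{\lambda\to0}\;\lambda^{2-d}\int_{y+\lambda Z_{\tau(y)}}Q(Y_\lambda)\ge\big(\psi(b(y),\tau(y))-\eta\big)\,v(L').$$

For small $\lambda$ and any point $z$, the set of $y\in\Sigma'$ with $z\in y+\lambda Z_{\tau(y)}$ lies in $B(z,\lambda(L+L'))$. By the uniform convergence, its measure is at most $(1+\eta)\lambda^{d-2}v(L+L')$. We multiply the last inequality by $\varphi(y)$ and integrate over $\Sigma'$. The theorems of Fatou and Fubini and the continuity of $\varphi$ yield
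$$(1+\eta)^{d-1}\liminf_{\lambda\to0}\int\varphi\,Q(Y_\lambda)\ge\int_{\Sigma'}\varphi\,(\psi-\eta)\,d\Ha^{d-2}.$$
Now we let $\Sigma'$ exhaust $\Sigma\cap\{\varphi>0\}$, and then $\eta\to0$.
\end{proof}

The following lemma is the central estimate. Let $\Go_r'=\{x\in\Go_r\mid|w_r(x)-I|\le\ell^7/r\}$.

\begin{lem}\label{lem:key}
As $\ell\to\infty$ we have, uniformly over all domains and configurations,
$$\int_{e^{\sqrt\ell}}^{e^\ell}\int_{\Go'_r}g(\Curl w_r)\,dx\drr\le(1+o(1))E.$$
\end{lem}

\begin{proof}
We consider a sequence of configurations with $\ell\to\infty$ and $E>0$, and suppress its index. We may assume that the frames $O$ converge. On the set of pairs $(x,r)$ in the domain of integration we use the measure $d\mathsf P=E^{-1}r^{-3}\,dx\,dr$. With $s(x,r)=g(r^2\Curl w_r(x))$, we have to show that $\limsup\int s\,d\mathsf P\le1$.

For each pair we take $R=R(x,r)$ from Lemma~\ref{lem:local} and define
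$$\beta(y)=r\big(R^T\tA(x+ry)-I\big),\qquad T=\Curl\beta,\qquad\mm=\sum_{j\ge0}2^{-j/2}m_0(x,r,2^{-j}r).$$
Then $s=g(R\int\varphi\,T)$, and $R\to I$ uniformly by \eqref{eq:loc1}. Lemmas~\ref{lem:scales} and~\ref{lem:mass} give
\begin{equation}\label{eq:moments}
\int m_0(x,r,2^{-j}r)\,d\mathsf P\lesssim1\quad\text{for }2^j\le\ell^4,\qquad\int\mm\,d\mathsf P\lesssim1.
\end{equation}
In the second bound we used $m_0\lesssim h$ for the terms with $2^j>\ell^4$.

\emph{Step 1: regularity of the circulations.} For $\rho=2^{-j}$ let $b_\rho(y)$ be the array of the circulations of $\beta$ around the coordinate squares of side $\rho$ at $y$. We work on $B=B(0,C_0/8)$. By definition,
$$\|b_\rho\|_{L^1(B)}\lesssim\rho^2m_0(x,r,\rho r)\lesssim\rho^{3/2}\mm,$$
and the same holds on a somewhat larger ball. Suppose that a square of side $\rho$ is shifted by a dyadic length $t\le\rho$ along a coordinate axis. Then its circulation changes by a sum of at most $4\rho/t$ circulations of squares of side $t$. Using binary expansions we obtain
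\begin{equation}\label{eq:shift}
\|b_\rho(\cdot+z)-b_\rho\|_{L^1(B)}\lesssim|z|^{1/2}\mm\qquad\text{for }|z|\le1.
\end{equation}
Moreover, $\rho^{-2}b_\rho$ is an average of four translates of $(\rho/2)^{-2}b_{\rho/2}$, and it tends to $T$ as $\rho\to0$. Summing over the scales gives
\begin{equation}\label{eq:weak}
|\langle T-\rho^{-2}b_\rho,f\rangle|\lesssim\rho^{1/2}\mm\,\|\nabla f\|_\infty\qquad\text{for }f\in C_c^1(B).
\end{equation}

\emph{Step 2: large and small values of $\mm$.} Let $K\ge1$. We have
$$s\lesssim m_0(x,r,r)\lesssim\sqrt K+m_{\sqrt K}(x,r,r).$$
Since $\mathsf P(\mm>K)\lesssim1/K$, Lemmas~\ref{lem:scales} and~\ref{lem:mass} give
$$\int_{\{\mm>K\}}s\,d\mathsf P\lesssim K^{-1/2}+o(1).$$

By \eqref{eq:shift} and the fractional Sobolev embedding, $\|b_1\|_{L^q(B)}\lesssim\mm$ for some $q=q(d)>1$. Squares which do not touch the core satisfy $|b_1|\lesssim|b_1|^q$, because their circulations lie in $R^T\Lambda$. Therefore $s\lesssim\|b_1\|_{L^1(B)}\lesssim\mm^q+h/r$, and
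$$\int_{\{\mm<1/K\}}s\,d\mathsf P\lesssim K^{1-q}+o(1).$$

It remains to treat the set $\{1/K\le\mm\le K\}$. Its measure is $\lesssim K$, and $s\lesssim K$ on it. Passing to a subsequence, we may assume that its measure tends to some $a>0$.

\emph{Step 3: the limit is a dislocation network.} We choose $(x,r)$ at random from this set, according to the normalised measure $\mathsf P$. By \eqref{eq:shift}, the family $(b_{2^{-j}})_{j\ge0}$ takes values in a fixed compact subset of $L^1(B)^{\mathbb N}$. By the theorems of Prokhorov and Skorokhod, we can pass to a subsequence and realise the random pairs on one probability space so that each $b_\rho$ converges in $L^1(B)$ almost surely. By \eqref{eq:weak}, $T$ then converges as a distribution. We denote the limits by $\bar b_\rho$ and $\bar T$.

By \eqref{eq:moments} and Fatou's lemma, the expectation of $\rho^{-2}\|\bar b_\rho\|_{L^1(B)}$ is bounded independently of $\rho$. So $\bar T$ is almost surely a finite measure. It is a closed form, being a limit of curls. Since $R\to I$ and $h/r\to0$, the circulations $\bar b_\rho$ lie in $\Lambda$ almost everywhere.

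Hence the slice of $\bar T$ by almost every coordinate $2$-plane is a finite measure which gives lattice values to almost all squares of dyadic side length. Its atoms lie in $\Lambda$. Its non-atomic part vanishes on almost all small squares, and so it is zero.

Now we use the rectifiable slices theorem \cite{wh,je}: a normal current is rectifiable with integer multiplicity if almost all its zero-dimensional coordinate slices are. We apply it on a smaller ball to the components of $\bar T$ in a basis of $\Lambda$. It follows that $\bar T$ has the form required in Lemma~\ref{lem:tangent}.

\emph{Step 4: the energy.} For $\delta>0$ and $0<\lambda<1$ let
$$V^{x,r}(y)=rV_\delta(x+ry),\qquad I_\lambda(x,r)=\int\varphi\,Q(k_\lambda*V^{x,r}).$$
By Fubini's theorem, \eqref{eq:LP} and \eqref{eq:V}, we have for every $\lambda$
\begin{equation}\label{eq:Il}
\int I_\lambda\,d\mathsf P\le\frac1E\int_0^\infty\!\!\int Q(k_{\lambda r}*V_\delta)\,dx\drr\le1+\omega(\delta).
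\end{equation}
By \eqref{eq:loc2}, the difference $\sym\beta-R^TV^{x,r}R$ tends to $0$ in $L^1(B)$. This is where $p>1$ and $h\le\ell^9$ are used. Thus every weak limit of $k_\lambda*V^{x,r}$ in $\{\varphi>0\}$ is compatible with $k_\lambda*\bar T$. Lemma~\ref{lem:tangent} gives, almost surely and along a fixed sequence $\lambda\to0$,
$$\liminf_{\lambda\to0}\,\liminf_{\ell\to\infty}I_\lambda\ge g\Big(\int\varphi\,d\bar T\Big)=\lim_{\ell\to\infty}s.$$
We take expectations, using Fatou's lemma twice on the left and dominated convergence on the right. With \eqref{eq:Il} we obtain
$$\lim\int_{\{1/K\le\mm\le K\}}s\,d\mathsf P\le1+\omega(\delta).$$
Letting $\delta\to0$ and $K\to\infty$ completes the proof.
\end{proof}

\subsubsection{A Chain Rule}\label{ss:chain}

The estimates above say nothing outside $\Go_r$. To discard that set we test the limit with functions of small amplitude, in the spirit of the criterion of Alberti and Mantegazza \cite{am} for special functions of bounded variation.

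Let $w$ be a smooth invertible field with columns $a_i$, and let $G=w^Tw-I$ and $\alpha=\Curl w$. A direct calculation gives Christoffel's formula
$$2a_i\cdot\partial_ja_l=(\partial_jG_{il}+\partial_lG_{ij}-\partial_iG_{jl})+(a_i\cdot\alpha_{jl}+a_l\cdot\alpha_{ij}+a_j\cdot\alpha_{il}).$$
We write it as
\begin{equation}\label{eq:chris}
\partial_jw=N_j(w)\nabla G+L_j(w)\alpha,
\end{equation}
with linear maps $N_j(w)$ and $L_j(w)$ which are smooth near $\SO(d)$. Antisymmetrising in $j$ and $l$ shows that
\begin{equation}\label{eq:anti}
(L_j(w)\alpha)e_l-(L_l(w)\alpha)e_j=\alpha_{jl}.
\end{equation}

\begin{lem}\label{lem:chain}
Let $A_\ep\to A_0$ in $L^1(\Omega)$ and $\limsup\En_\ep(A_\ep,\Co_\ep;\Omega)\le\bar\En$. Let $\ell$ be large and $e^{\sqrt\ell}\le r\le e^{2\ell}$. Let $F$ be a smooth function of a matrix with
$$|F|\le\ell^7/r,\qquad|DF|\lesssim1,\qquad|D^2F|\le r/\ell^6.$$
Let $\eta\in C_c^\infty(\Omega)$ with $|\eta|\le1$. Then there are functions $\chi$ with values in $[0,1]$, vanishing outside $\Go_r$, such that for all $j$
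$$\limsup_{\ep\to0}\bigg|\int_\Omega F(A_0)\,\partial_j\eta+\ep^{d-1}\!\int\eta(\ep x)\,\chi\,DF(w_r)\big[L_j(w_r)\Curl w_r\big]\,dx\bigg|\lesssim\ell^{-3/2}\bar\En.$$
The second integral is written in lattice units.
\end{lem}

\begin{proof}
Let $w=w_r$ and $\chi=\min\{1,\dist(\cdot,\R^d\setminus\Go_r)/r\}$. For small $\ep$, the part of the support of $\eta(\ep\,\cdot)$ where $\chi\ne1$ has volume $\lesssim r^2E/\ell^9$. Therefore the first integral is the limit of
$$\ep^{d-1}\int\chi F(w)\,\partial_j[\eta(\ep x)]\,dx.$$
We integrate by parts. The term containing $F(w)\partial_j\chi$ is $\lesssim(\ell^7/r)\cdot r^{-1}\cdot r^2E/\ell^9=\ell^{-2}E$. In the other term we insert \eqref{eq:chris}. It remains to estimate the part containing $\nabla G$.

On $\Go_r$, Lemma~\ref{lem:local} gives $|w-R|+r|\nabla w|\lesssim(\sqrt h+h)/r$. Moreover, $|G|\lesssim|\sym(R^Tw-I)|+|w-R|^2$, and $\fint|V_\delta|\lesssim\sqrt h/r$. With \eqref{eq:loc2} and $h\le\ell^9$ we obtain
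$$|G|\lesssim\sqrt h/r,\qquad|\nabla w|\lesssim\ell^{9/2}\sqrt h/r^2.$$
We integrate by parts once more, moving the derivative off $G$. There are three terms.
\begin{itemize}
\item If the derivative falls on $DF(w)N_j(w)$, we get $\lesssim r\ell^{-6}\int\ell^{9/2}h\,r^{-3}\lesssim\ell^{-3/2}E$.
\item If it falls on $\chi$, we get $\lesssim r^{-1}\cdot(\ell^{9/2}/r)\cdot r^2E/\ell^9=\ell^{-9/2}E$.
\item If it falls on $\eta(\ep x)$, the Cauchy--Schwarz inequality gives $O(\ep\cdot\ep^{-d/2}E^{1/2})=o(\ep^{1-d})$.
\end{itemize}
Since $\ep^{d-1}E=\En_\ep$, the lemma follows.
\end{proof}

\subsubsection{An Upper Bound}\label{ss:upper}

\begin{lem}\label{lem:upper}
With $\alpha=n\wedge(R-I)$ and $\ell=|\log\theta|$ we have $\Phi(R,n)\le(1+o(1))\,g(\alpha)\,\ell$ as $\theta\to0$, uniformly in $n$.
\end{lem}

\begin{proof}
The unit ball of $g$ is the convex hull of the compact set consisting of $0$ and the forms $b\otimes\tau/\psi(b,\tau)$. Those with large $b$ lie in its interior. By Carath\'eodory's theorem we can write
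$$\alpha=\sum_i\lambda_i\,b_i\otimes\tau_i,\qquad g(\alpha)=\sum_i\lambda_i\psi(b_i,\tau_i),$$
with a bounded number of terms, bounded $b_i\ne0$, and $0<\lambda_i\lesssim\theta$. We work in lattice units and set
$$H=\ell/\theta,\qquad s=\sqrt\ell/\theta,\qquad s_i=(H/\lambda_i)^{1/2}\gtrsim s.$$

\emph{The slab.} Let $\Sigma_i$ be the union of the translates of $\Pi_{\tau_i}^\perp$ through a square lattice of spacing $s_i$ in $\Pi_{\tau_i}$. We shift these lattices independently and uniformly at random, and write $\Sigma=\bigcup_i\Sigma_i$. There are periodic fields $\beta_i$ with
$$\Curl\beta_i=b_i\otimes\tau_i\,\big(\Ha^{d-2}|_{\Sigma_i}-\lambda_i/H\big),$$
which differ by $O(1/s_i)$ from the copy of $\beta_{b_i,\tau_i}$ at the nearest dislocation. To obtain them, cut off $\beta_{b_i,\tau_i}$ in one cell and add a smooth periodic field with the missing curl, which has mean zero. In particular $|\beta_i|\lesssim1/\dist(\cdot,\Sigma_i)$. The field
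$$A=I+\frac{x\cdot n}H(R-I)+\sum_i\beta_i$$
has curl $\sum_ib_i\otimes\tau_i\,\Ha^{d-2}|_{\Sigma_i}$. So it is the gradient of a map $v_0:\R^d\setminus\Sigma\to\R^d/\Lambda$.

We use this field in the slab $0<x\cdot n<H$. There we take as core the unit neighbourhood of $\{\dist(\cdot,\Sigma)\le\ell^{1/4}\}$. Outside the core all $\beta_i$ are $o(1)$, and $A-\sum_i\beta_i$ is within $O(\theta^2)$ of a rotation close to $I$. Hence
$$W(A)\le(1+o(1))\sum_iQ(\beta_i)+o(1)\sum_i|\beta_i|^2+C\sum_{i\ne j}|\beta_i||\beta_j|+\theta^3.$$
The mixed terms have expectation $O(s^{-2})$ by independence. The expected energy per unit area of the slab, including the core, is therefore at most
$$\sum_i\lambda_i\big(\psi(b_i,\tau_i)+o(1)\big)\log s_i+O(\theta\sqrt\ell)=(1+o(1))\,g(\alpha)\,\ell.$$
Here we used $\log s_i=\ell+\frac12\log\ell+\frac12\log(\theta/\lambda_i)$.

\emph{The faces of the slab.} We connect $v_0$ to $Rx$ in the layer $H<x\cdot n<H+s$, using a version of the averaging argument of Hardt, Kinderlehrer and Lin \cite{hkl}. Let $c$ be uniformly distributed in $\R^d/\Lambda$. Let $\phi_1,\dots,\phi_d\in\R/\Z$ be the coordinates of $v_0-Rx+c$ in a basis of $\Lambda$. We set
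$$t=\frac{x\cdot n-H}s,\qquad\varrho=\min\Big\{1,\frac{\dist(x,\Sigma)}s\Big\},\qquad z_j=(1-t)\varrho\,e^{2\pi i\phi_j}+t.$$
Since $\theta s/H=1/s$, we have $|\nabla z_j|\lesssim1/s$. Let $v$ be the map for which $v-Rx+c$ has the coordinates $\arg z_j/2\pi$. It equals $v_0$ at $t=0$ and $Rx-c$ at $t=1$. In the layer we use $A=\nabla v$, and we add to the core the unit neighbourhood of $\{\min_j|z_j|\le\ell^{1/4}/s\}$. Outside the core,
$$|A-R|\lesssim\big(s\min_j|z_j|\big)^{-1}\le\ell^{-1/4}.$$

Given $\varrho$, the probability over $t$ and $c$ that $|z_j|\le u$ is $\lesssim u^2/\varrho$. The expectation of $1/\varrho$ is bounded. So the expected energy per unit area of the layer, including its core, is $\lesssim s\cdot s^{-2}\ell=\theta\sqrt\ell$.

We treat the other face in the same way, with $I$ in place of $R$, and set $A=I$ or $A=R$ beyond the layers. Outside the core, $A$ is the gradient of a locally Lipschitz map into $\R^d/\Lambda$, so we have a configuration. For each $\ep$ we choose a realisation whose energy in $\ep^{-1}\square_n$ is at most its expectation. After rescaling, these configurations are admissible in the definition of $\Phi(R,n)$.
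\end{proof}

\subsubsection{Results}\label{ss:results}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We pass to a subsequence along which the energy measures $\En_\ep(A_\ep,\Co_\ep;\cdot)$ converge weakly to a measure $\mu$.

We apply Lemma~\ref{lem:local} on a grid of cubes of side $r=\ep^{-2/3}$ in lattice units. This gives a piecewise constant rotation field. By \eqref{eq:loc1} and the Cauchy--Schwarz inequality, in the original units its local $L^1$-distance from $A_\ep$ tends to zero. Its total variation on a compact set is at most a constant times the energy in a neighbourhood, plus $O(\ep^{1/6})$. Also $\dist(A_\ep,\SO(d))\to0$ in $L^2$. So a subsequence converges in $L^2$ to some $A_0\in BV(\Omega,\SO(d))$ with
\begin{equation}\label{eq:BV}
|DA_0|\lesssim\mu.
\end{equation}

Let $\ell$ be large, $\delta=e^{-\ell}$ and $r_*=\ell^6/\delta$. For an entry $w_{jl}$ we consider $F(w)=\delta\exp(iw_{jl}/\delta)$. This function satisfies the hypotheses of Lemma~\ref{lem:chain} for all $r\in[r_*,4r_*]$. By Lemma~\ref{lem:scales}, including the monotonicity of $P_0$,
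$$\int_{r_*}^{4r_*}P_0(r)\drr\lesssim E/\ell.$$
We apply Lemma~\ref{lem:chain} and \eqref{eq:crude} on an open set $\Omega'\Subset\Omega$ and integrate over $r$, using Fatou's lemma. We obtain $|D(F(A_0))|(\Omega')\lesssim\mu(\overline{\Omega'})/\ell$. Hence, as measures,
\begin{equation}\label{eq:final}
|D(F(A_0))|\lesssim\mu/\ell.
\end{equation}

By the chain rule in $BV$ \cite[Theorem~3.96]{afp}, the diffuse part of $D(F(A_0))$ has the same total variation as that of $D(A_0)_{jl}$. Letting $\ell\to\infty$ shows that it vanishes.

On the set $J_\delta=\{x\in J\mid\delta/2<\theta\le\delta\}$, the jump of $F(A_0)$ is comparable to the jump of $(A_0)_{jl}$. Summing \eqref{eq:final} over the entries gives
$$\int_{J_\delta}\theta|\log\theta|\,d\Ha^{d-1}\lesssim\mu(J_\delta).$$
We add these inequalities over all small dyadic $\delta$, and use \eqref{eq:BV} for the remaining jumps.
\end{proof}

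\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound let $\ell=|\log\theta|$ and $\alpha=n\wedge(R-I)$. We take an admissible sequence in $\square_n$ with energies at most $\bar\En=\Phi(R,n)+\theta$, and denote its limit by $A_0$. We choose a linear functional $\zeta\le g$ with $\zeta(\alpha)=g(\alpha)$.

For $e^{\sqrt\ell}\le r\le e^\ell$ we define $F(w)=f(|w-I|)(w-I)$. Here $f$ is a smooth function with values in $[0,1]$ such that
$$f=1\text{ on }[0,\ell^6/r],\qquad f=0\text{ on }[\ell^7/r,\infty),\qquad t|f'(t)|+t^2|f''(t)|\lesssim1/\log\ell.$$
For large $\ell$, this $F$ satisfies the hypotheses of Lemma~\ref{lem:chain}. Moreover,
$$DF(w)=f(|w-I|)\operatorname{Id}+O(1/\log\ell).$$
Since $\theta\le1/r$, we have $F(A_0)=A_0-I$. So $\Curl F(A_0)=\alpha\,\Ha^{d-1}|_{\{x\cdot n=0\}}$.

Let $\eta\in C_c^\infty(\square_n)$ take values in $[0,1]$. We antisymmetrise the estimate of Lemma~\ref{lem:chain}, use \eqref{eq:anti} and apply $\zeta$. This gives
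$$g(\alpha)\int_{\{x\cdot n=0\}}\eta\le\liminf_{\ep\to0}\ep^{d-1}\bigg(\int_{\Go_r'}g(\Curl w_r)+\frac C{\log\ell}\int_{\Go_r}|\Curl w_r|\bigg)+C\ell^{-3/2}\bar\En.$$
We integrate with respect to $dr/r$ and use Fatou's lemma. The first term on the right is controlled by Lemma~\ref{lem:key}, and the second by \eqref{eq:crude} and Lemma~\ref{lem:scales}. Letting $\eta$ increase to $1$, we arrive at
$$(\ell-\sqrt\ell)\,g(\alpha)\le\Big(1+o(1)+\frac C{\log\ell}+C\ell^{-1/2}\Big)\big(\Phi(R,n)+\theta\big).$$
None of the errors depends on $n$. Since $g(\alpha)$ is comparable to $\theta$, the theorem follows.
\end{proof}

\subsection{Some Concrete Models}

Let $\Lambda=a\Z^d$, and let $Q$ be isotropic with shear modulus $G$ and Poisson ratio $0\le\nu\le\frac12$. Let $R$ be a rotation by the small angle $\vartheta>0$. To first order we may replace $R-I$ in Theorem~\ref{thm:sharp} by the corresponding skew matrix.

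\subsubsection{The Square Lattice}

For $d=2$ and plane strain, \eqref{eq:psi} gives $\psi=G|b|^2/(4\pi(1-\nu))$. Since $|b|^2\ge a(|b_1|+|b_2|)$ on $\Lambda$, with equality for the shortest vectors, $g$ is a multiple of the $\ell^1$-norm.

\begin{corol}
For $n=(\cos\phi,\sin\phi)$ we have, as $\vartheta\to0$,
$$\Phi(R,n)=(1+o(1))\,\frac{Ga\,(|\cos\phi|+|\sin\phi|)}{4\pi(1-\nu)}\;\vartheta\,|\log\vartheta|.$$
\end{corol}

This is the coefficient predicted in \cite{rs}.

\subsubsection{The Cubic Lattice}

For $d=3$ we identify $\tau$ with the unit tangent $t$ of the dislocation. Let $b_\parallel$ and $b_\perp$ be the parts of $b$ parallel and orthogonal to $t$. With $\kappa=\nu/(1-\nu)\in[0,1]$, formula \eqref{eq:psi} gives
$$\psi(b,t)=\frac G{4\pi}\big(|b_\parallel|^2+(1+\kappa)|b_\perp|^2\big).$$

\begin{corol}
Let $R$ be the rotation by $\vartheta$ about $e_3$. As $\vartheta\to0$, the twist boundary and the symmetric tilt boundary have the energies
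$$\Phi(R,e_3)=(1+o(1))\,\frac{Ga}{2\pi}\,\vartheta|\log\vartheta|,\qquad
\Phi(R,e_1)=(1+o(1))\,\frac{Ga}{4\pi(1-\nu)}\,\vartheta|\log\vartheta|.$$
\end{corol}

\begin{proof}
Up to sign and to first order, $n\wedge(R-I)$ equals $\vartheta(e_1\otimes e_1+e_2\otimes e_2)$ in the first case and $\vartheta\,e_1\otimes e_3$ in the second. These decompositions give the upper bounds for $g$. The lower bounds follow from the inequalities
$$\psi(b,t)\ge\frac{Ga}{4\pi}(b_1t_1+b_2t_2),\qquad\psi(b,t)\ge\frac{Ga}{4\pi}(1+\kappa)\,b_1t_3\qquad(b\in\Lambda).$$
The first holds because $|b|^2\ge a|b|$. The second is trivial for $b_1=0$. For $b=\pm ae_1$ it follows from $1+\kappa u^2\ge(1+\kappa)u$ with $u=(1-t_1^2)^{1/2}$. For all other $b$ it follows from $|b|^2\ge2a|b_1|$.
\end{proof}

\end{document}
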